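# The capacity region of the Gaussian dirty multiple-access channel for P₂ ≥ 8

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gaussian multiple-access channel with an additive Gaussian state known noncausally to one encoder. Yang, Liang, Shamai and Poor found its corner points and sum capacity. We determine the whole capacity region whenever the uninformed user has signal-to-noise ratio P₂ ≥ 8, for all values of the other two powers. For every P₂ we also determine the region near the top corner, provided those two powers are unequal. The converse rests on a bound for the capacity of an additive-noise channel in terms of the Fisher information of the noise, with equality in the Gaussian case. The same bound gives the capacity region of the weak Gaussian Z-interference channel in an explicit parameter range.

## 1. Introduction

Logarithms are natural, and $\mathsf C(x)=\frac12\log(1+x)$. The channel is
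$$Y=X_1+X_2+S+Z,$$
where $S\sim N(0,Q)$ and $Z\sim N(0,1)$ are independent and i.i.d. over time. The encoders send independent messages $M_1,M_2$ under average power constraints $P_1,P_2$. Only encoder 1 knows the state sequence. Assume $P_1,P_2,Q>0$. Let $\mathcal C$ be the capacity region and put $C_2=\mathsf C(P_2)$.

For $\rho\in[-1,1]$ write
$$D=P_1(1-\rho^2),\qquad B=(\sqrt Q+\rho\sqrt{P_1})^2,\qquad A=B+D.$$

### 1.1 Previous results

**Inner bound.** For $\rho\in(-1,0]$ and $\alpha\in[0,1]$ put
$$s_\alpha=\frac{(1-\alpha)^2BD}{D+\alpha^2B},\qquad \beta_\alpha=\frac{D}{D+\alpha^2B}.$$
Let $\mathcal G$ be the closure of the set of nonnegative pairs that satisfy, for some such $\rho,\alpha$,
$$R_1\le\tfrac12\log\frac{\beta_\alpha(1+A)}{1+s_\alpha},\quad
R_2\le\mathsf C\Big(\frac{P_2}{1+s_\alpha}\Big),\quad
R_1+R_2\le\tfrac12\log\frac{\beta_\alpha(1+A+P_2)}{1+s_\alpha}.\tag{1}$$
Kotagiri and Laneman [2] proved $\mathcal G\subseteq\mathcal C$ by generalized dirty paper coding. In our parametrization, $X_1+S=X_0+\tilde S$, where $\tilde S\sim N(0,B)$ is a multiple of $S$ and $X_0\sim N(0,D)$ is independent of $S$. Their auxiliary variable is $X_0+\alpha\tilde S$.

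**Outer bounds.** The main theorem of Yang, Liang, Shamai and Poor [1, Theorem 1] gives, for every $\delta\in(0,1]$,
$$R_1\le f(\delta)+\tfrac12\log\Big(1+\frac{1+P_2-\delta}{P_2\delta}\Big[e^{2c_1\sqrt{C_2-R_2}+2(C_2-R_2)}-1\Big]\Big),\tag{2}$$
where
$$f(\delta)=\max_{\rho\in[-1,0]}\tfrac12\log\frac{(1+A+P_2)(D+\delta)}{(A+\delta)(1+P_2)}.$$
The constant $c_1=c_1(P_1,P_2,Q)>0$ comes from the Wasserstein method of Polyanskiy and Wu [3]. Theorem 2 of [1] adds that, for some $\rho\in[-1,0]$,
$$R_1\le\mathsf C(D),\qquad R_1+R_2\le\mathsf C(D)+\mathsf C\Big(\frac{P_2}{1+A}\Big).\tag{3}$$

These bounds give the corner points and the sum capacity. They give all of $\mathcal C$ when the sum capacity equals the helper capacity $C_{\rm helper}=\max\{R_2:(0,R_2)\in\mathcal C\}$. Otherwise they leave open the boundary between the sum-rate face and the largest value of $R_2$. The helper capacity itself was known only in certain parameter ranges [4]. I know of no later improvement for this channel.

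**Related work.** The same difficulty arises for the weak Gaussian Z-interference channel. Gohari and Nair [5] and Gohari, Nair and Ng [6] strengthened the bound of [3] near Costa's corner point. As Liu [8] records, the region and even its exact slope at that corner remained open. Costa, Nair, Ng and Wang [7] conjectured a Gaussian extremality property that would settle that channel. Liu disproved it for some parameters and proved local optimality of Gaussians for others. He singled out the problem
$$\sup\big\{h(X+W)-h(W)-\tfrac12J(W):\ X,W\text{ independent},\ EX^2\le P\big\},\tag{4}$$
where $J$ is Fisher information, as containing much of the remaining difficulty.

### 1.2 New results

**Theorem 1.**

(a) If $P_2\ge8$, then $\mathcal C=\mathcal G$ for all $P_1$ and $Q$.

(b) For every $P_2$, if $P_1\ne Q$, there is $\epsilon>0$ such that $\mathcal C$ and $\mathcal G$ coincide on $\{R_2>C_2-\epsilon\}$.

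(c) The bound (2) holds with $c_1=0$ whenever $R_2>\frac12\log8$. It also holds with $c_1=0$ whenever $\delta$ and $C_2-R_2$ are below a positive threshold depending only on $P_2$.

Part (a) includes the helper capacity for $P_2\ge8$. Part (b) extends the top corner point of [1], which exists when $C_{\rm helper}=C_2$, to an exact description of the region near it.

The main tool is the following inequality. Write $\operatorname{Var}X=E|X-EX|^2$.

**Theorem 2.** Let $X,W$ be independent random vectors in $\mathbb R^n$ with finite second moments and $J(W)<\infty$. If $P\ge7K>0$, then
$$2I(X;X+W)\le n\log\Big(1+\frac PK\Big)+\frac{\operatorname{Var}X-nP+P\,(KJ(W)-n)}{K+P}.\tag{5}$$
In particular, $I(X;X+W)\le n\,\mathsf C(PJ(W)/n)$ whenever $\operatorname{Var}X\le nP$ and $PJ(W)\ge7n$.

Equality holds for $X\sim N(0,PI)$ and $W\sim N(0,KI)$. Taking $K=P/(P-1)$ shows that Gaussians are global maximizers in (4), among laws with finite second moments, for $P\ge8$.

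**Theorem 3.** Consider the Z-interference channel
$$Y_1=X_1+Z_1,\qquad Y_2=aX_1+X_2+Z_2,\qquad 0<a<1,$$
with standard Gaussian noises and powers $P_1,P_2$. On $\{R_2>\frac12\log8\}$, its capacity region coincides with the union over $p\in[0,P_1]$ of
$$R_1\le\mathsf C(p)+\mathsf C\Big(\frac{a^2(P_1-p)}{1+a^2p+P_2}\Big),\qquad R_2\le\mathsf C\Big(\frac{P_2}{1+a^2p}\Big).\tag{6}$$
If $P_2\ge7(1+a^2P_1)$, this union is the whole capacity region.

Differentiating (6) at $p=0$ gives the exact slope at Costa's corner for every $P_2>7$:
$$\frac{dR_1}{dR_2}=-\frac{1+P_2-a^2}{a^2P_2}.$$

**Method.** Widely separated Gaussian mixtures nearly attain equality in (5), so one cannot just compare $W$ with a single Gaussian. Eldan, Lehec and Shenfeld [9] studied the same phenomenon for the log-Sobolev inequality. We decompose $W$ twice. The first decomposition gives sub-Gaussian components at a controlled cost in Fisher information. The second splits these into components satisfying a Poincaré inequality, to which an improved log-Sobolev inequality applies.

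### 1.3 Notation and quoted facts

The score of $W$ is $\psi_W=\nabla\log p_W(W)$, and $J(W)=E|\psi_W|^2$. We use de Bruijn's identity, Tweedie's formula, and the standard identities
$$E\psi_W=0,\qquad E\langle W,\psi_W\rangle=-n,\qquad \psi_{W+X}=E[\psi_W\mid W+X],$$
the last for $X$ independent of $W$.

For a law $\mu$ with finite second moment $m_2(\mu)$ and finite $J(\mu)$, let $\mathsf H(\mu)$ and $\mathsf F(\mu)$ be its entropy and Fisher information relative to $N(0,I)$:
$$2\mathsf H(\mu)=m_2(\mu)-2h(\mu)+n\log2\pi,\qquad \mathsf F(\mu)=J(\mu)-2n+m_2(\mu).\tag{7}$$
The Gaussian log-Sobolev inequality says $2\mathsf H\le\mathsf F$. We use the following improvement.

**Theorem (Fathi, Indrei and Ledoux [10, Theorem 1]).** Let $0<\lambda<1$. If $\mu$ is centered and $\lambda\operatorname{Var}_\mu\varphi\le\int|\nabla\varphi|^2d\mu$ for all smooth $\varphi$, then
$$2\mathsf H(\mu)\le\frac{1-\lambda+\lambda\log\lambda}{(1-\lambda)^2}\,\mathsf F(\mu).$$

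For $\lambda=1/7$ the constant is $7(6-\log7)/36<0.79<45/56$.

## 2. Two decompositions

Call a law $\eta$ on $\mathbb R^n$ *admissible* if $J(\eta)<\infty$ and
$$\int e^{\langle\theta,y\rangle}\,d\eta(y)\le e^{9|\theta|^2/4}\qquad\text{for all }\theta\in\mathbb R^n.\tag{8}$$
Such a law is centered and has $m_2(\eta)\le9n/2$.

**Lemma 4.** Every admissible $\eta$ satisfies $2\mathsf H(\eta)\le c\,\mathsf F(\eta)$, where $c=45/56$.

*Proof.* **An extremal decomposition.** Put
$$\Psi(\mu)=2h(\mu)+7J(\mu)+m_2(\mu)$$
when $J(\mu)$ and $m_2(\mu)$ are finite, and $\Psi(\mu)=\infty$ otherwise. The log-Sobolev inequality gives $2h+J\ge0$, so $\Psi\ge6J+m_2$.

The functional $\Psi$ is weakly lower semicontinuous. To see this, let $\mu_j\to\mu$ weakly with $\Psi(\mu_j)$ bounded. The densities $p_j$ have bounded second moments, and $\sqrt{p_j}$ is bounded in $H^1$. Rellich's theorem gives $p_j\to p$ in $L^1$, where $p$ is the density of $\mu$. Sobolev's inequality, the moment bound and Hölder's inequality then give $\int|p_j-p|^{1\pm r}\to0$ for small $r>0$. Since $|x\log x|\le C_r(x^{1-r}+x^{1+r})$, we get $h(\mu_j)\to h(\mu)$. Finally, $J$ and $m_2$ are lower semicontinuous.

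Consider the probability measures $\Lambda$ on the space of laws such that $\int\mu\,d\Lambda(\mu)=\eta$. They form a weakly closed set. This set is tight, because $\int m_2\,d\Lambda=m_2(\eta)$ and $m_2$ has compact sublevel sets. Hence some such $\Lambda$ minimizes $\int\Psi\,d\Lambda$. The minimum is at most $\Psi(\eta)$, so $J$ and $h$ are $\Lambda$-integrable.

**The components satisfy a Poincaré inequality.** Fix $\varphi\in C_c^\infty$ and $t>0$ with $2t\|\varphi\|_\infty<1$. Put $\bar\varphi=\varphi-\int\varphi\,d\mu$ and $\mu^\pm=(1\pm t\bar\varphi)\mu$. Direct calculation gives
$$h(\mu^+)+h(\mu^-)=2h(\mu)-t^2\operatorname{Var}_\mu\varphi+O(t^4),$$
$$\frac{J(\mu^+)+J(\mu^-)}2=J(\mu)+t^2\int\frac{|\nabla\varphi|^2}{1-t^2\bar\varphi^2}\,d\mu.$$
For $\Lambda$-almost every $\mu$ we have $\Psi(\mu^+)+\Psi(\mu^-)\ge2\Psi(\mu)$. Otherwise, splitting the offending components would lower $\int\Psi\,d\Lambda$.

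Let $t\to0$ along a sequence, and let $\varphi$ range over a countable $C^1$-dense set. We obtain, for almost every $\mu$,
$$\operatorname{Var}_\mu\varphi\le7\int|\nabla\varphi|^2d\mu.$$
This extends to all smooth $\varphi$ by density, truncation and cutoff.

**Averaging.** Let $b_\mu$ be the mean of $\mu$, and put
$$\iota=h(\eta)-\int h\,d\Lambda=\int \mathrm{KL}(\mu\|\eta)\,d\Lambda\ge0,$$
$$\Delta=\int J\,d\Lambda-J(\eta),\qquad v=\int|b_\mu|^2d\Lambda.$$
The inequality $\int\Psi\,d\Lambda\le\Psi(\eta)$ says $\Delta\le2\iota/7$. By (8) and the variational formula for relative entropy,
$$\mathrm{KL}(\mu\|\eta)\ge\sup_\theta\big(\langle\theta,b_\mu\rangle-\tfrac94|\theta|^2\big)=|b_\mu|^2/9,$$
so $v\le9\iota$.

Apply the Fathi–Indrei–Ledoux theorem to the centered translate of each $\mu$, and integrate. By (7),
$$2\mathsf H(\eta)+2\iota-v\le c\,(\mathsf F(\eta)+\Delta-v).$$
Therefore
$$2\mathsf H(\eta)-c\,\mathsf F(\eta)\le\Big(9(1-c)+\frac{2c}7-2\Big)\iota=-\frac{\iota}{392}\le0.\qquad\blacksquare$$

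The next lemma uses the maximum-likelihood approximation of a law by Gaussian mixtures. The optimality condition (10) is classical; see Lindsay [11].

**Lemma 5.** Let $W$ have a positive $C^1$ density, finite second moment and finite Fisher information. There is a random vector $U$, jointly distributed with $W$, such that the conditional law $\eta_u$ of $W-U$ given $U=u$ is almost surely admissible, and
$$0\le2E\,\mathsf H(\eta_U)\le\tfrac78z,\qquad\text{where } z=J(W)-2n+E|W-U|^2.\tag{9}$$

*Proof.* Let $p$ be the density of $W$ and let $\phi(y)=e^{-|y|^2/9}$. Minimize $-E\log(\pi*\phi)(W)$ over subprobability measures $\pi$. The integrand is nonnegative, and the objective is finite at $\pi=\delta_0$. A minimizer exists by vague compactness and Fatou's lemma. It has mass one, since otherwise rescaling would improve it. Put $q=\pi*\phi$.

Differentiate along $(1-t)\pi+t\delta_u$ at $t=0^+$, using monotone convergence of the difference quotients. This gives
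$$G(u):=E\,\frac{\phi(W-u)}{q(W)}\le1\qquad\text{for every }u.\tag{10}$$
Since $\int G\,d\pi=1$, we have $G=1$ $\pi$-almost everywhere.

Give $(U,W)$ the law $\pi(du)\,\phi(w-u)\,p(w)q(w)^{-1}dw$, whose marginals are $\pi$ and $p$. Completing the square,
$$E\big[e^{\langle\theta,W-u\rangle}\mid U=u\big]=e^{9|\theta|^2/4}\,G(u+\tfrac92\theta)\le e^{9|\theta|^2/4}.$$
Thus (8) holds for $\eta_u$, and $U\in L^2$.

Put $\hat U=E[U\mid W]$ and $m=E|U-\hat U|^2$. Since $\nabla\log q(W)=-\frac29(W-\hat U)$, the conditional score of $W$ given $U$ is
$$\psi_W+\tfrac29(U-\hat U).$$
The vector $U-\hat U$ is orthogonal to all square-integrable functions of $W$. Hence $E\,J(\eta_U)=J(W)+\frac4{81}m<\infty$, so $\eta_U$ is admissible. By (7),
$$E\,\mathsf F(\eta_U)=z+\tfrac4{81}m.$$
On the other hand, adding $W-U$ to the conditional score gives
$$E\,\mathsf F(\eta_U)=E\big|(\psi_W+W-\hat U)-\tfrac79(U-\hat U)\big|^2\ge\tfrac{49}{81}m.$$
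Thus $z\ge\frac{45}{49}E\,\mathsf F(\eta_U)$. Lemma 4 now gives (9), because $\frac{45}{56}\cdot\frac{49}{45}=\frac78$. ∎

## 3. Proof of Theorem 2

We first record a bound that will be used again. Let $X$ be independent of $(U,W)$ and let $k,P>0$. Define $\varepsilon$ by $E|W-U|^2=n(k+\varepsilon)$, and let $\eta_u$ be the conditional law of $(W-U)/\sqrt k$. Then
$$I(X;X+W)\le I(X;X+W\mid U)\le h(X+W-U)-h(W\mid U).$$
The Gaussian maximum-entropy bound and concavity of the logarithm give
$$2h(X+W-U)\le n\log\big(2\pi e(k+P)\big)+\frac{\operatorname{Var}X-nP+n\varepsilon}{k+P}.$$
By (7), $2h(W\mid U)=n\log(2\pi ek)+n\varepsilon/k-2E\,\mathsf H(\eta_U)$. Therefore
$$2I(X;X+W)\le n\log\Big(1+\frac Pk\Big)+\frac{\operatorname{Var}X-nP}{k+P}-\frac{P}{k+P}\cdot\frac{n\varepsilon}k+2E\,\mathsf H(\eta_U).\tag{11}$$

To prove (5), scale so that $K=1$. We may assume that $W$ has a smooth positive density: adding a small independent Gaussian does not increase $J(W)$, and mutual information is weakly lower semicontinuous.

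Take $U$ from Lemma 5, with $(U,W)$ independent of $X$, and take $k=1$. Then $z=J(W)-n+n\varepsilon\ge0$. Since $P\ge7$,
$$2E\,\mathsf H(\eta_U)\le\tfrac78z\le\frac P{1+P}\big(J(W)-n+n\varepsilon\big).$$
Substitute this in (11). The terms in $\varepsilon$ cancel, leaving (5). The last assertion of the theorem is the case $K=n/J(W)$. ∎

## 4. A high rate forces entropy growth

**Proposition 6.** Let $V,X,Z$ be independent random vectors in $\mathbb R^n$ with finite second moments, where $Z\sim N(0,I)$ and $\operatorname{Var}X\le nP_2$. Put $V_t=V+\sqrt t\,Z$. Suppose that $s\ge0$ and
$$I(X;X+V_1)\ge n\,\mathsf C\Big(\frac{P_2}{1+s}\Big).$$
Let $0<\delta\le1$ and $\lambda=P_2/(1+s+P_2)$. Assume either

(i) $P_2\ge7(1+s)$, or

(ii) $(s+\delta)/(1+s)\le(\lambda/3)^{17}$.

Then
$$h(V_1)-h(V_\delta)\ge\frac n2\log\frac{1+s}{s+\delta}.\tag{12}$$

*Proof.* Center $X$ and divide it by $\sqrt{1+s}$. For $k=(s+t)/(1+s)$ put $W_k=V_t/\sqrt{1+s}$. Only the marginal laws of the $W_k$ matter, so we couple them to have Brownian increments in $k$. Put
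$$P=\frac{P_2}{1+s},\qquad L=1+P,\qquad \kappa=\frac{s+\delta}{1+s}.$$
Then $\lambda=P/L$, $E|X|^2\le nP$, and $2I(X;X+W_1)\ge n\log L$.

Define
$$g(k)=k-k^2J(W_k)/n.$$
By de Bruijn's identity, (12) is equivalent to
$$\int_\kappa^1\frac{g(k)}{k^2}\,dk\le0.\tag{13}$$

The function $g$ is nondecreasing. Indeed, let $\zeta_k=W_k+k\psi_{W_k}$. Tweedie's formula and the projection identity for scores give $E[\zeta_k\mid W_{l}]=\zeta_{l}$ for $l>k$. So $E|\zeta_k|^2$ is nonincreasing, and expanding the square shows that it equals a constant minus $ng(k)$.

**Case (i).** Theorem 2 with $K=1$ gives $J(W_1)\ge n$. Thus $g(1)\le0$, and (13) follows by monotonicity.

**Case (ii).** This case is needed only for Theorem 1(b) and the second half of Theorem 1(c). By case (i) we may assume $L<8$. Put $k_0=(\lambda/2)^5>\kappa$ and $g_0=g(k_0)$. We show that $g_0\le0$ and that the later growth of $g$ is controlled by $|g_0|$.

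*Step 1: the sign of $g_0$.* Apply Lemma 5 to $W_{k_0}/\sqrt{k_0}$, and multiply the resulting vector by $\sqrt{k_0}$ to obtain $U$. Take $X$ and the later Brownian increments independent of $(U,W_{k_0})$.

For $k\ge k_0$ we have $E|W_k-U|^2=n(k+\varepsilon)$, with $\varepsilon$ independent of $k$. Let $\eta^k_u$ be the conditional law of $(W_k-U)/\sqrt k$, and put $H(k)=\frac2nE\,\mathsf H(\eta_U^k)$. The quantity $z$ in (9) equals $n(\varepsilon-g_0)/k_0$. Hence
$$\varepsilon\ge g_0,\qquad H(k_0)\le(\varepsilon-g_0)/k_0.$$

Each $\eta_u^k$ is admissible, since $\frac92k_0+(k-k_0)\le\frac92k$. De Bruijn's identity and Lemma 4 give
$$\frac d{dk}\,2\mathsf H(\eta^k_u)=-\frac{\mathsf F(\eta_u^k)}k\le-\frac{56}{45k}\,2\mathsf H(\eta^k_u).$$
Consequently
$$H(1)\le k_0^{11/45}(\varepsilon-g_0)\le\tfrac\lambda2(\varepsilon-g_0).$$
Inequality (11) at $k=1$, together with the hypothesis, gives $\lambda\varepsilon\le H(1)$. Thus $\varepsilon\le-g_0$, and we conclude that
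$$g_0\le0,\qquad|\varepsilon|\le|g_0|,\qquad H(k_0)\le2|g_0|/k_0.\tag{14}$$

*Step 2: interpolation.* Let $k(\tau)=L\tau(1-\lambda\tau)$. Then $k(1)=1$ and $k(\tau)+\tau^2P=L\tau$. Choose $\tau_0\in(0,1)$ with $k(\tau_0)=k_0$. We have $\tau_0\ge k_0/L$, and concavity gives $k(\tau)\ge k_0$ on $[\tau_0,1]$. On this interval put
$$T_\tau=\tau X+W_{k(\tau)},\qquad \mathcal E(\tau)=\tfrac2nI(X;T_\tau)+\log(1-\lambda\tau).$$
The hypothesis says $\mathcal E(1)\ge0$. Apply (11) to $\tau_0X$ and $W_{k_0}$, with parameters $k_0$ and $\tau_0^2P$. By (14), this gives $\mathcal E(\tau_0)\le3|g_0|/k_0$.

Write $T=T_\tau$ and $W=W_{k(\tau)}$. The vector $T$ contains nondegenerate independent Gaussian noise. The gradient formula for linear Gaussian channels with inputs of finite second moment [12], written in terms of the score, is
$$\frac d{d\tau}h(T)=\frac{k'(\tau)}2J(T)-E\langle X,\psi_T\rangle.$$
We have $E\langle\psi_T,\psi_W\rangle=J(T)$, $E\langle X,\psi_W\rangle=0$ and $k'=L(1-2\lambda\tau)$. Expanding the square therefore gives
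$$0\le E\Big|\psi_T-(1-\lambda\tau)\psi_W+\frac XL\Big|^2\le-\frac2L\frac d{d\tau}h(T)+(1-\lambda\tau)^2J(W)+\frac{nP}{L^2}.$$
Since $I(X;T)=h(T)-h(W)$ and $\frac d{d\tau}h(W)=\frac{k'}2J(W)$,
$$\mathcal E'(\tau)\le L\lambda^2\tau^2\frac{J(W)}n+\lambda-\frac\lambda{1-\lambda\tau}=-w(\tau)\,g(k(\tau)),$$
where
$$w(\tau)=\frac{L\lambda^2\tau^2}{k(\tau)^2},\qquad\int_0^1w\,d\tau=\lambda^2\le1.$$
Integrating from $\tau_0$ to $1$ yields
$$\int_{\tau_0}^1w(\tau)\big(g(k(\tau))-g_0\big)\,d\tau\le\frac{4|g_0|}{k_0}.$$

*Step 3: conclusion.* On $[\tau_0,1]$ we have $g(k(\tau))-g_0\ge0$ and $k'/k^2\le w/(\lambda\tau_0)^2$. Substituting $k=k(\tau)$, which does not require $k(\tau)$ to be monotone, gives
$$\int_{k_0}^1\frac{g(k)-g_0}{k^2}\,dk\le\frac{4L^2|g_0|}{\lambda^2k_0^3}\le2^{23}\lambda^{-17}|g_0|.$$
Also $g\le g_0\le0$ on $[\kappa,k_0]$. Therefore
$$\int_\kappa^1\frac{g(k)}{k^2}\,dk\le|g_0|\Big(2^{23}\lambda^{-17}+1-\frac1\kappa\Big)\le0,$$
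because $1/\kappa\ge3^{17}\lambda^{-17}$ and $3^{17}>2^{24}$. This proves (13). ∎

## 5. Proof of Theorem 1

Fix a code of length $n$; all signals now denote vectors in $\mathbb R^n$. Put
$$r_1=I(M_1;Y)/n,\qquad r_2=I(X_2;Y)/n\le C_2.$$
By Fano's inequality, a sequence of codes achieving $(R_1,R_2)$ has $\liminf r_i\ge R_i$. The set $\mathcal G$ is closed, and is closed under decreasing either rate. It therefore suffices to prove the assertions for the pairs $(r_1,r_2)$.

### 5.1 The outer bound

The elementary estimates here follow [1]. Let $V=X_1+S$, which is independent of $X_2$, so that $Y=X_2+V_1$. Define $\rho\in[-1,1]$ by $E\langle X_1,S\rangle=n\rho\sqrt{P_1Q}$. Then $E|V|^2\le nA$, and hence
$$h(V_1)\le\tfrac n2\log\big(2\pi e(1+A)\big),\qquad nr_2+h(V_1)=h(Y)\le\tfrac n2\log\big(2\pi e(1+A+P_2)\big).\tag{15}$$

Let $0<\delta\le1$. Since $(E\langle S,V_\delta\rangle)^2=n^2QB$, a scalar multiple of $V_\delta$ estimates $S$ with mean square error at most $nQ(D+\delta)/(A+\delta)$. Thus
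$$I(S;V_\delta)\ge\frac n2\log\frac{A+\delta}{D+\delta}.$$
Data processing gives $I(M_1;V_\delta)\ge nr_1$. As $M_1$ and $S$ are independent,
$$h(V_\delta)-\tfrac n2\log(2\pi e\delta)\ge I(M_1,S;V_\delta)\ge nr_1+\tfrac n2\log\frac{A+\delta}{D+\delta}.\tag{16}$$
At $\delta=1$, (15) and (16) show that $(r_1,r_2)$ satisfies (3).

If $r_2>0$, define $s\ge0$ by $r_2=\mathsf C(P_2/(1+s))$. Whenever Proposition 6 applies to $(s,\delta)$, combining (12), (15) and (16) gives
$$r_1\le\frac12\log\frac{(1+A+P_2)(D+\delta)(s+\delta)}{(A+\delta)\,\delta\,(1+s+P_2)}.\tag{17}$$
For fixed $D$, the right sides of (3) and (17) are nonincreasing in $A$. We may therefore replace $\rho$ by $-|\rho|$ in both, and we do so.

**Proof of (c).** We have $e^{2(C_2-r_2)}-1=P_2s/(1+s+P_2)$, and so
$$1+\frac{1+P_2-\delta}{P_2\delta}\big(e^{2(C_2-r_2)}-1\big)=\frac{(1+P_2)(s+\delta)}{\delta(1+s+P_2)}.$$
Thus (17), maximized over $\rho$, is exactly (2) with $c_1=0$. Condition (i) of Proposition 6 is equivalent to $r_2\ge\frac12\log8$. Condition (ii) holds when $\delta$ and $C_2-r_2$ are small enough in terms of $P_2$. The bound is continuous and decreasing in $r_2$, so it passes to achievable pairs. ∎

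### 5.2 Matching the inner bound

For $D>0$ and $\delta\in[0,1]$, choose $\alpha=D/(D+\delta)$ in (1). Then
$$s_\alpha=\sigma(\delta):=\frac{\delta^2B}{(D+\delta)^2+BD},\qquad
\beta_\alpha=\frac{(D+\delta)(\sigma(\delta)+\delta)}{(A+\delta)\,\delta},\tag{18}$$
with $\beta_\alpha=D/A$ at $\delta=0$. There are two cases.

**Case 1: $r_2\le\mathsf C(P_2/(1+\sigma(1)))$.** At $\delta=1$, the first and third constraints of (1) are exactly (3). Hence $(r_1,r_2)\in\mathcal G$.

This also covers $D=0$. There $\sigma(1)=A$, and (3) gives $r_1=0$ and $r_2\le\mathsf C(P_2/(1+A))$. The pair lies in $\mathcal G$ by letting $\rho\downarrow-1$.

**Case 2: $r_2>\mathsf C(P_2/(1+\sigma(1)))$.** Now $s<\sigma(1)$ and $B,D>0$. Choose $\delta\in[0,1)$ with $\sigma(\delta)=s$. We claim:

$$\text{if (i) or (ii) holds for this pair }(s,\delta),\text{ then }(r_1,r_2)\in\mathcal G.\tag{19}$$

Indeed, (17) and (18) give
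$$r_1\le\frac12\log\frac{\beta_\alpha(1+A+P_2)}{1+s+P_2}.$$
If $s=\delta=0$, this follows by letting $\delta\downarrow0$ in (17). Adding $r_2$ gives the third constraint of (1). The second holds with equality. The first follows from the last display because $s\le A$. This proves (19).

**Proof of (a).** Only Case 2 needs attention. Put
$$x=\frac{P_2B}{(1+D)(1+A)}.$$
By (18), $P_2/(1+\sigma(1))=P_2-x$. The condition defining Case 2, the sum bound in (3), and $r_1\ge0$ give
$$1+P_2-x<e^{2r_2}\le(1+D)\Big(1+\frac{P_2}{1+A}\Big)=1+P_2-x+D(1-x).$$
Hence $x<1$, and so $e^{2r_2}>P_2$. If $P_2\ge8$, condition (i) holds, and (19) finishes the proof. ∎

**Proof of (b).** Suppose there is a sequence of codes with $r_2\to C_2$ and $(r_1,r_2)\notin\mathcal G$. All of them are in Case 2, and $s\to0$. Pass to a subsequence along which $\rho\to\rho_*$.

If $B(\rho_*)>0$, the equation $\sigma(\delta)=s$ forces $\delta\to0$. Condition (ii) then holds eventually, contradicting (19).

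Otherwise $\rho_*=-\sqrt{Q/P_1}$, which lies in $(-1,0)$ because $P_1\ne Q$. Put
$$\ell(\rho)=\frac12\log\frac{D(1+A+P_2)}{A(1+P_2)}.$$
At $\rho_*$ we have $A=D>0$. Thus $\ell(\rho_*)>0$, and (3) gives $\limsup r_1\le\ell(\rho_*)$. Since $B$ vanishes to second order at $\rho_*$ and $D'(\rho_*)>0$, we have $\ell'(\rho_*)>0$.

Choose $\rho'\in(\rho_*,0)$ with $\ell(\rho')>\ell(\rho_*)$. Taking $\alpha=1$ in (1) shows that $(\ell(\rho'),C_2)\in\mathcal G$. This point eventually dominates $(r_1,r_2)$, again a contradiction. ∎

## 6. Proof of Theorem 3

The rates (6) are achieved by standard Han–Kobayashi superposition [13]. User 1 sends a private layer of power $p$ and a common layer of power $P_1-p$. Both receivers decode the common layer first. Because $a<1$, receiver 2 limits its rate.

For the converse, fix a code and put $r_i=I(X_i;Y_i)/n$ and $V=aX_1$. If $r_2\le\mathsf C(P_2/(1+a^2P_1))$, then (6) holds with $p=P_1$.

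Otherwise $r_2=\mathsf C(P_2/(1+a^2p))$ for some $p\in[0,P_1)$. Condition (i) holds with $s=a^2p$ if $r_2\ge\frac12\log8$. It holds automatically if $P_2\ge7(1+a^2P_1)$. We have
$$nr_1=h(V_{a^2})-\tfrac n2\log(2\pi ea^2),\qquad nr_2+h(V_1)\le\tfrac n2\log\big(2\pi e(1+a^2P_1+P_2)\big).$$
Proposition 6 with $\delta=a^2$ gives
$$r_1\le\frac12\log\frac{(1+p)(1+a^2P_1+P_2)}{1+a^2p+P_2},$$
which is the first bound in (6). Fano's inequality completes the proof. ∎

## 7. What remains open

For $P_2<8$ this paper does not determine all of $\mathcal C$. Section 5 shows that any point of $\mathcal C\setminus\mathcal G$ must have $R_2\le\frac12\log8$ and, if $P_1\ne Q$, also $R_2\le C_2-\epsilon$.

The constant 7 in Theorem 2 is not claimed to be optimal, but some threshold is necessary. On a fraction $\theta$ of the coordinates, use Gaussian input of variance $P/\theta$ and Gaussian noise of variance $\theta$. On the other coordinates, use zero input and noise of arbitrarily large variance. Then $J(W)/n\to1$ and $2I(X;X+W)/n=\theta\log(1+P/\theta^2)$. For $\theta$ slightly below 1, this exceeds $\log(1+P)$ whenever $\log(1+P)<2P/(1+P)$. The best constant in Theorem 2 therefore lies between $3.92$ and $7$.
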